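\documentclass[11pt,a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\cH}{\mathcal H}
\newcommand{\e}{\varepsilon}
\newcommand{\hex}{\mathrm{hex}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title{The Wulff shape of planar elastic crystals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A large cluster of atoms at zero temperature is expected to be a single crystal whose shape minimizes an anisotropic surface energy. For atoms which move freely in the plane under a pair potential, this was known only for special non-smooth potentials whose ground states are subsets of a lattice. We prove it for a class of elastic potentials which contains all the Lennard-Jones-type potentials of Theil's crystallization theorem, including those of infinite range.

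We show that the least energy of $N$ atoms is $-3N+c\sqrt N+o(\sqrt N)$, and that all almost minimizers converge, up to rigid motions, to one Wulff shape with one lattice orientation. For short-range wells the shape is the regular hexagon. We describe an arbitrary configuration by a lattice coordinate with a rotational gluing rule, which resembles the boundary condition in the disclination model of Cesana and van Meurs. The central step is a smoothing of this coordinate which preserves the rule.
\end{abstract}

\section{Introduction}

The subject of this paper is the shape of a cluster $X\subset\R^2$ of $N$ atoms which minimizes
\[
 E(X)=\frac12\sum_{x\ne y\in X}V(|x-y|)
\]
when $N$ is large. No lattice is prescribed, so the atoms may form voids, dislocations, disclinations and grains of different orientations.

The classical prediction goes back to Wulff \cite{Wu}: the cluster is a single crystal, and its shape minimizes an anisotropic perimeter at fixed area. To derive this from $E$ is the macroscopic part of the crystallization problem; see the survey \cite{BL}. The bulk part was solved by Theil \cite{Th06} for smooth potentials with a narrow well and a weak tail: the least energy per atom tends to that of the triangular lattice. The recent works \cite{OAI,MS} treat the bulk problem at prescribed density for completely monotone and Coulomb interactions. The shape of a free cluster is decided at the next order, $\sqrt N$. At this order a polycrystal competes with a single crystal, since it can pay for grain boundaries by exposing cheaper surfaces.

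Three lines of work concern this order. First, for sticky discs \cite{HR} and for Radin's piecewise linear potential \cite{Ra}, ground states are subsets of the triangular lattice. Au Yeung, Friesecke and Schmidt \cite{AFS} deduced from this property that they converge to a hexagon; see \cite{Sch} for the rate. For elastic short-range potentials, \cite{AFS} gives subsequential convergence to a set of finite perimeter and leaves its shape open. Polycrystals of sticky discs are studied in \cite{DNP,FKS}. Second, surface energies with elastic relaxation are derived in \cite{Th11} for a mass-spring model, where the reference lattice is fixed. Third, Lauteri and Luckhaus \cite{LL} proved $BV$ compactness of the orientation, and Fortuna, Garroni and Spadaro \cite{FGS} derived a grain boundary energy, in a continuum model with dislocation cores. There the strain field is single-valued, and there is no free surface. To our knowledge, neither the limit shape nor the existence of the coefficient of $\sqrt N$ has been established for any pair potential with a smooth well.

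Our main result, Theorem \ref{thm}, establishes both for Theil's whole class. Like \cite{Th06}, it requires the well to be narrow, and it does not cover the classical $12$--$6$ potential.

A related construction appears in the treatment of a disclination by Cesana and van Meurs \cite{CvM}. They interpolate the atoms piecewise affinely and encode the defect by a boundary condition which glues the two sides of a wedge by a rotation. They prove a density theorem which respects this condition, and use geometric rigidity to show that the condition costs energy. In their glued lattice, the inverse of the deformation comes back rotated by $\pm\pi/3$ after one turn around the defect. Like them, we use piecewise affine interpolation and geometric rigidity. We describe \emph{every} configuration by a local inverse of the deformation, which obeys a similar gluing rule.

The mathematical difficulty is that the number and positions of the defects are now unknown, so that the inverse cannot be made single-valued by a controlled family of cuts. We therefore smooth it in a way which commutes with the gluing rule, and work only with quantities which the rule leaves unchanged. This yields an approximate divergence theorem for functions of the orientation, Proposition \ref{p:div}. It provides compactness, a lower bound for grain boundaries which is strong enough to exclude polycrystals, and a calibration for the hexagon.

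Section \ref{s:model} introduces the model. In Section \ref{s:limit} we state Theorem \ref{thm} and reduce it to several technical statements, which are proved in Section \ref{s:tech} and the Appendix. Section \ref{s:phys} discusses what the theorem says about defects, and Section \ref{s:future} lists questions which remain open.

\section{The atomistic energy $E$}\label{s:model}

We identify $\R^2$ with $\mathbb C$. Let $a_k=e^{ik\pi/3}$, and let $\Lambda=\mathbb Za_0+\mathbb Za_1$ be the triangular lattice, which has density $\rho=2/\sqrt3$. For a small $\alpha>0$ we consider potentials $V:(0,\infty)\to\R\cup\{+\infty\}$, finite on $(1-\alpha,\infty)$, such that
\begin{itemize}
\item[(V1)] $V\ge1/\alpha$ on $(0,1-\alpha]$;
\item[(V2)] $V$ is $C^2$ near $1$, and $\Phi(s):=V(1+s)-V(1)-V'(1)s\ge s^2/2$ for $|s|<\alpha$;
\item[(V3)] on $[1+\alpha,4/3]$, $V$ is bounded and $V\ge-\alpha$;
\item[(V4)] on $(4/3,\infty)$, $V$ is $C^2$ with $|V''(r)|\le\alpha r^{-7}$, and $V(r)\to0$ as $r\to\infty$;
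\item[(V5)] $\sum_{\lambda\in\Lambda\setminus0}V(|\lambda|)=-6$ and $\sum_{\lambda\in\Lambda\setminus0}|\lambda|V'(|\lambda|)=0$.
\end{itemize}
Condition (V5) fixes the units: $\Lambda$ is stress-free and has energy $-3$ per atom. The potentials of \cite[Theorem 1.1]{Th06} satisfy (V1)--(V5). We call $V$ \emph{short-range} if moreover $V\ge0$ on $[1+\alpha,4/3]$ and $V=0$ on $(4/3,\infty)$. This allows smooth wells which vanish beyond $1+\alpha$.

Throughout, $\alpha$ is smaller than an absolute constant. Constants $c,C>0$ are absolute unless a dependence is indicated. By (V4) and (V5),
\[
 |V^{(j)}(r)|\le\alpha r^{-5-j}\quad(r>4/3,\ j\le2),\qquad V(1)=-1+O(\alpha),\qquad V'(1)=O(\alpha),
\]
and $V\ge-2$ everywhere. For a finite set $X$ we define the excess energies
\[
 h(x)=3+\frac12\sum_{y\in X\setminus\{x\}}V(|x-y|),\qquad \cE(X)=\sum_{x\in X}h(x)=E(X)+3\#X.
\]
We call $X$ \emph{separated} if all its distances exceed $1-\alpha$. The following reduction is standard; compare \cite{Th06}.

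\begin{lem}\label{l:sep}
Every finite $X$ has a separated subset $X'$ with $\cE(X)\ge\cE(X')+\#(X\setminus X')$.
\end{lem}

\begin{proof}
Let $x$ have the largest number $m$ of other atoms within distance $1-\alpha$, and suppose $m\ge1$. Every square of side $1/2$ contains at most $m+1$ atoms. Hence $\sum_{y\ne x}V(|x-y|)\ge m/\alpha-C(m+1)\ge0$, and removing $x$ lowers $\cE$ by at least $3$. We repeat this until $m=0$.
\end{proof}

Let $X$ be separated. A \emph{bond} $b$ joins two atoms at distance less than $1+\alpha$, and its strain is $s_b=|b|-1$. Bonds do not cross. Two bonds at one atom make an angle of at least $\pi/3-C\alpha$, so the number $\deg x$ of bonds at $x$ is at most $6$. We call $x$ \emph{regular} if $\deg x=6$, and a \emph{defect} otherwise. The neighbors of a regular atom lie within $C\alpha$ of the vertices of a regular hexagon, and by separation there is no further atom within distance $8/5$. We compare $h$ with the non-negative local energy
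\begin{equation}\label{d}
 d(x)=\frac{6-\deg x}2+\frac12\sum_{b\ni x}\Phi(s_b)+\frac12\sum_{y:\,1+\alpha\le|x-y|\le4/3}V^+(|x-y|),\qquad D(X)=\sum_{x\in X}d(x).
\end{equation}
If $V$ is short-range, then $h=d$. Deleting atoms raises $d(x)$ by at most $3$, and only if an atom within distance $2$ of $x$ is deleted.

A \emph{triangle} is the closed convex hull of three mutually bonded atoms. Triangles are faces of the planar bond graph. Let $U$ be their union. On a triangle let $\sigma$ be the largest $|s_b|$ of its sides, and set $\sigma=0$ outside $U$. The set $\partial U$ is the union of the \emph{boundary edges}, that is, of the bonds with a triangle on exactly one side.

\begin{lem}\label{l:edges}
Each boundary edge can distribute a unit mass among those of its endpoints which are defects, in such a way that each atom $x$ receives at most $6d(x)$.
\end{lem}

\begin{proof}
Suppose that $xy$ is a boundary edge and $x$ is regular. Let $z$ be the neighbor of $x$ next to $y$ on the side without a triangle. Then $|y-z|=1+O(\alpha)$ and $yz$ is not a bond. So $y$ is a defect, and on that side the angle at $y$ between $yx$ and the next bond is at least $2\pi/3-C\alpha$. Such an edge gives its mass to $y$. Every other boundary edge gives $1/2$ to each endpoint.

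A defect lies on an even number of boundary edges, hence on at most four. This settles the case $\deg y\le4$, where $d(y)\ge1$. If $\deg y=5$, there is room for only one angle of size $2\pi/3-C\alpha$. Then $y$ receives at most $1+1+\frac12+\frac12=3\le6d(y)$.
\end{proof}

Next we introduce the lattice coordinate. Every atom in the interior of $U$ lies in exactly six triangles. Hence on every open disc in $U$ there is a continuous map $Z$ which, on each triangle, is an orientation-preserving affine map onto a triangle of $\Lambda$. It is a local homeomorphism with $\dist(\nabla Z,SO(2))\le C\sigma$. Two choices of $Z$ are related by the \emph{gluing rule}
\begin{equation}\label{glue}
 Z\longmapsto a_kZ+\lambda,\qquad k\in\mathbb Z,\ \lambda\in\Lambda.
\end{equation}
Continuation around a hole in $U$ can produce a non-trivial map \eqref{glue}. The disclinations of \cite{CvM} have $k=\pm1$, and a dislocation has $k=0$, $\lambda\ne0$. With the complex derivatives $\partial,\bar\partial$, we define on $U$ the \emph{orientation}
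\[
 \theta=-\arg\partial Z\in\T:=\R/\tfrac\pi3\mathbb Z,\qquad\text{and we set}\quad \psi_X=\mathbf 1_Ue^{6i\theta}.
\]
Both are unchanged by \eqref{glue}. We write $|\theta|$ for the distance to $0$ in $\T$. The orientation is constant on each triangle, and its jump across a common side of two triangles is at most $C$ times their larger value of $\sigma$.

\section{Continuum limit}\label{s:limit}

We define the surface tension as the least energy per length of a straight surface, allowing arbitrary relaxation and reconstruction. Given a unit vector $\nu$, use orthonormal coordinates $(z_1,z_2)$ with $z_2=z\cdot\nu$, and let $Q=(-1,1)^2$. A sequence of finite separated sets $X_k$ with scales $T_k\to\infty$ is \emph{flat with normal $\nu$ and energy $g\in\R$} if
\begin{itemize}
\item[(F1)] $\psi_{X_k}(T_k\,\cdot)\to\mathbf 1_{\{z_2<0\}}$ in $L^1(Q)$;
\item[(F2)] $T_k^{-1}\sum_xd(x)\delta_{x/T_k}$ converges weakly-$*$ in $Q$ to a multiple $\hat g$ of the length measure on $\{z_2=0\}$;
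\item[(F3)] $T_k^{-1}\sum_x\varphi(x/T_k)h(x)\to g\int\varphi(z_1,0)\,dz_1$ for all Lipschitz $\varphi$ with compact support in $Q$.
\end{itemize}
Let $\gamma(\nu)$ be the infimum of all such $g$. It has the symmetries of $\Lambda$. The Wulff shape of $V$ is
\[
 \cW=\{z:z\cdot\nu\le\gamma(\nu)\text{ for all unit vectors }\nu\}.
\]
Counting broken bonds at a straight cut through $\Lambda$ gives the surface tension of sticky discs,
\[
 \gamma_\hex(\nu)=\frac\rho2\sum_{k=0}^2|a_k\cdot\nu|=\rho\max_ka_k\cdot\nu.
\]
It is the support function of a regular hexagon $\cW_\hex$ of inradius $1$ and area $2\sqrt3$.

\begin{thm}\label{thm}
There is $\alpha_0>0$ such that the following holds for all $\alpha<\alpha_0$ and all $V$ satisfying {\rm(V1)--(V5)}.
\begin{itemize}
\item[\rm(a)] With $c_V=2\sqrt{|\cW|/\rho}$,
\[
 \inf_{\#X=N}E(X)=-3N+c_V\sqrt N+o(\sqrt N).
\]
\item[\rm(b)] Let $\#X_N=N$ and $E(X_N)\le\inf_{\#X=N}E(X)+o(\sqrt N)$. After a rigid motion of each $X_N$,
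\[
 \frac1N\sum_{x\in X_N}\delta_{x/\sqrt N}\rightharpoonup\rho\,\mathbf 1_{\Omega_V}\,dz,\qquad \Omega_V=\frac{\cW}{\sqrt{\rho|\cW|}}.
\]
Moreover, for every $\e>0$, all but $o(N)$ atoms $x$ have exactly six other atoms within distance $3/2$, one within $\e$ of each $x+a_k$.
\item[\rm(c)] $(1-C\alpha)\cW_\hex\subset\cW\subset(1+C\alpha)\cW_\hex$. If $V$ is short-range, then $\cW=\cW_\hex$ and $c_V=\sqrt{12}$.
\end{itemize}
\end{thm}

\subsection{Classical results on rigidity and perimeter}

The rigidity theorem \cite[Theorem 3.1]{FJM} states that for a bounded Lipschitz domain $B$ and $u\in H^1(B;\R^2)$,
\begin{equation}\label{FJM}
 \min_{O\in SO(2)}\|\nabla u-O\|_{L^2(B)}\le C_B\|\dist(\nabla u,SO(2))\|_{L^2(B)},
\end{equation}
where $C_B$ is invariant under similarities of $B$. Korn's inequality is the same statement with the skew-symmetric matrices in place of $SO(2)$. We need both only on discs and regular hexagons.

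Wulff's theorem \cite{FM91} states that if $K$ is a convex body with $0$ in its interior and support function $\gamma_K$, and $A$ has finite area and perimeter, then
\begin{equation}\label{Wulff}
 \int_{\partial^*A}\gamma_K(\nu)\,d\cH^1\ge2\sqrt{|K||A|}.
\end{equation}
For $|A|>0$, equality holds only if $A$ is a translate of a dilate of $K$, up to a null set. We also use the standard facts on traces, blow-ups and the coarea formula in $BV$ \cite{AFP}.

\subsection{Proof of Theorem \ref{thm}}

We use five statements from Section \ref{s:tech}:
\begin{itemize}
\item weighted sums of $h$ and $d$ agree up to a factor $1+O(\alpha)$ (Proposition \ref{p:loc});
\item sequences with $\cE=O(\sqrt N)$ have polycrystals $(\Omega,\theta)$ as limits, with an energy measure $\mu$ (Proposition \ref{p:cpt});
\item polygons can be built with surface energy $\int\gamma$ (Proposition \ref{p:up});
\item $\gamma$ is close to $\gamma_\hex$, and equal to it for short-range $V$ (Proposition \ref{p:hex});
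\item every limit satisfies $\mu(\R^2)\ge2\sqrt{|\cW||\Omega|}$, with equality only for a single Wulff crystal (Proposition \ref{p:poly}).
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm}]
Part (c) follows from Proposition \ref{p:hex}.

\textbf{Upper bound.} Given $\e>0$, choose finitely many of the half-planes defining $\cW$ whose intersection is a polygon $\Pi$ with $|\Pi|\le|\cW|+\e$. Its side lengths $l_i$ and normals $\nu_i$ satisfy $\sum l_i\gamma(\nu_i)=2|\Pi|$. Proposition \ref{p:up} gives sets $Y_R$ with $\#Y_R=\rho|\Pi|R^2+O(R)$ and $\cE(Y_R)\le(2|\Pi|+\e)R$ for large $R$. Choose $R=\sqrt{N/(\rho|\Pi|)}-O(1)$ such that $0\le N-\#Y_R=O(\sqrt N)$. Place the missing atoms far away in a round piece of $\Lambda$, at a cost of $O(N^{1/4})$. Letting $N\to\infty$ and $\e\to0$ gives the upper bound in (a).

\textbf{Compactness.} Let $X_N$ be as in (b) and $R=\sqrt N$. By Lemma \ref{l:sep} and \eqref{coer}, after removing $O(R)$ atoms we may assume that $X_N$ is separated, $\cE(X_N)\le(c_V+o(1))R$ and $D(X_N)=O(R)$. The sets $A_N=U/R$ have bounded perimeter by Lemma \ref{l:edges}, and $|A_N|\to1/\rho$ by \eqref{count}. The Sobolev inequality on the squares $S$ of the unit grid shows that $\sum_S|A_N\cap S|^{1/2}$ is bounded. If we order the squares by decreasing $|A_N\cap S|$, the first $m$ of them therefore cover $A_N$ up to area $O(1/m)$.

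Start from any subsequence. Along a further one, for each pair $m,m'$ the distance between the $m$-th and the $m'$-th square either stays bounded or diverges. Choose one square from each class of squares at bounded distance, center $X_N$ there, and apply Proposition \ref{p:cpt}. We obtain at most countably many limits $(\Omega_j,\theta_j,\mu_j)$ with $\sum_j|\Omega_j|=1/\rho$.

\textbf{Lower bound.} Take cut-off functions at scale $R$ around finitely many of the centers. For large $N$ their supports are disjoint. By Proposition \ref{p:loc}, the sum of $h$ against the complementary weight is at least $-o(R)$. Hence, by Proposition \ref{p:poly},
\begin{equation}\label{chain}
 c_V\ge\liminf\frac{\cE(X_N)}R\ge\sum_j\mu_j(\R^2)\ge2\sqrt{|\cW|}\sum_j\sqrt{|\Omega_j|}\ge c_V.
\end{equation}
This proves (a). Equality forces exactly one $\Omega_j$ to have positive area. By Proposition \ref{p:poly}, after a rigid motion it equals $\Omega_V$ and has orientation $0$. No area is lost, so $\psi_{X_N}(R\,\cdot)\to\mathbf 1_{\Omega_V}$ in $L^1(\R^2)$. Since the subsequence was arbitrary, this holds for the whole sequence with suitable rigid motions. Now \eqref{count} gives the first claim in (b). The second follows because $\theta\to0$ in measure, while the number of defects, the number of removed atoms and $\sum s_b^2$ are all $O(R)$.
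\end{proof}

\section{Technical steps in the proof of Theorem \ref{thm}}\label{s:tech}

We begin with a weighted form of Theil's energy estimate \cite{Th06}. Its proof is in the Appendix.

\begin{prop}[Localization]\label{p:loc}
Let $X$ be separated, let $\varphi:\R^2\to[0,1]$, and set $\omega(x)=\sup_y|\varphi(x)-\varphi(y)|/(1+|x-y|)$. Then
\[
 \Big|\sum_{x\in X}\varphi\,(h-d)\Big|\le C\sum_{x\in X}\big(\alpha\varphi d+\omega^{1/2}d+\omega d^{1/2}\big).
\]
\end{prop}

The choice $\varphi=1$ gives
\begin{equation}\label{coer}
 (1-C\alpha)D(X)\le\cE(X)\le(1+C\alpha)D(X).
\end{equation}
Suppose that $\#X=O(R^2)$ and $D(X)=O(R)$. Then $\sum d^{1/2}$ and $\int\sigma$ are $O(R^{3/2})$. So for a weight $\varphi(\cdot/R)$ with $\varphi$ Lipschitz, the terms containing $\omega$ are $O(R^{1/2})$. Also, all but $O(R)$ atoms lie in six triangles, each of area $\sqrt3/4+O(\sigma)$. Hence, for bounded Lipschitz $\varphi$,
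\begin{equation}\label{count}
 R^{-2}\sum_{x\in X}\varphi(x/R)-\rho\int_{U/R}\varphi\longrightarrow0\qquad(R\to\infty).
\end{equation}

\subsection{Smoothing under the gluing rule}

On a triangle with $|\theta|<\pi/6$, take the branch of $\nabla Z$ with $|\arg\partial Z|<\pi/6$ and define, in the standard coordinates of $\R^2$,
\[
 J=\rho\,(\partial_2\operatorname{Im}Z,\,-\partial_1\operatorname{Im}Z)=\rho e^{i\theta}+O(\sigma).
\]
The flux of $J$ through a side is $0$ or $\pm1$, since $\operatorname{Im}Z$ changes by $0$ or $\pm\sqrt3/2$ along it.

For a boundary edge $\beta$, let $\theta_\beta$ be the orientation of its triangle, $n$ the outer normal of $U$, and $\varphi(\beta)$ the value of $\varphi$ at its midpoint. Given $L$, let $\sigma_\beta$ be the maximum of $\sigma$ within distance $20L$ of $\beta$.

\begin{prop}[Approximate divergence theorem]\label{p:div}
For each $L\ge2$ there are $\alpha_L,C_L>0$ such that the following holds for $\alpha<\alpha_L$ and separated $X$. Let $F\in C^2(\T)$. Let either $v$ be a constant unit vector, or $v=J$ and $\operatorname{supp}F\subset[-\frac1{20},\frac1{20}]$. Then for all Lipschitz $\varphi$,
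\begin{multline*}
 \Big|\int_UF(\theta)\,v\cdot\nabla\varphi-\int_{\partial U}\varphi F(\theta)\,v\cdot n\,d\cH^1\Big|\\
 \le\frac CL\|F\|_{C^2}\int|\varphi|\sigma^2+C_L\sum_\beta|\varphi(\beta)|\,\sigma_\beta F_\beta+C_L\|F\|_{C^2}\Lip\varphi\int\sigma,
\end{multline*}
where $F_\beta=\max\{|F'(t)|:|t-\theta_\beta|\le C_L\sigma_\beta\}$ and $C$ does not depend on $L$.
\end{prop}

\begin{proof}
Let $\tau(z)=\dist(z,\R^2\setminus U)$. Let $\sigma_L(z)^2$ be the mean of $\sigma^2$ on $B(z,2L)$, and $\sigma^*(z)$ the maximum of $\sigma$ on $B(z,10L)$. Note that $\int\sigma^*+\sum_\beta\sigma_\beta\le C_L\int\sigma$.

\textit{Step 1: smoothing.} Let $\eta_L$ be a standard radial mollifier supported in $B(0,L)$. Where $\tau\ge2L$, set $Z_L=Z*\eta_L$, using a branch of $Z$ on $B(z,2L)$. By \eqref{FJM} on this disc there is a rotation $O$ with
\begin{equation}\label{moll}
 |\nabla Z_L(z)-O|+L|\nabla^2Z_L(z)|\le C\sigma_L(z).
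\end{equation}
As $\nabla Z$ is constant on triangles, also $|\nabla Z-O|\le C_L\sigma^*(z)$ on $B(z,L)$. Hence $Z_L-Z$ and its gradient are at most $C_L\sigma^*$.

Choose a smooth cut-off $\zeta$ with bounded first and second derivatives which is $0$ on $\{\tau\le2L\}$ and $1$ on $\{\tau\ge3L\}$. Put
\[
 \tilde Z=Z+\zeta\,(Z_L-Z).
\]
The map $Z\mapsto\tilde Z$ commutes with \eqref{glue}. So $\tilde Z$ defines a single-valued orientation $\tilde\theta$ on $U$, and a field $\tilde J$ on $\{|\tilde\theta|<1/10\}$, by the formulas for $\theta$ and $J$. Let $\tilde v=v$ or $\tilde v=\tilde J$ in the two cases. This field is bounded and divergence-free in each triangle, and its normal component is continuous across common sides. The quantities
\begin{equation}\label{rough}
 |\nabla\tilde Z-\nabla Z|,\qquad|\nabla\tilde\theta|\ \text{ inside triangles},\qquad\text{the jumps of $\tilde\theta$ across common sides}
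\end{equation}
are at most $C_L\sigma^*$, which is small if $\alpha<\alpha_L$. Near $\partial U$ we have $\tilde Z=Z$.

\textit{Step 2: the compatibility condition.} On $\{\tau>3L\}$ let $p=\partial\tilde Z$ and $q=\bar\partial\tilde Z$. Dividing $\bar\partial p=\partial q$ by $p$ gives
\[
 -i\,\bar\partial\tilde\theta=\partial\Big(\frac qp\Big)-\bar\partial\log|p|+\frac qp\,\frac{\partial p}p.
\]
Every term is unchanged by \eqref{glue}. Since $\tilde\theta$ is real, the real and imaginary parts determine its whole gradient. By \eqref{moll} we obtain single-valued $G_j$ and $g_j$, $j=1,2$, with
\begin{equation}\label{compat}
 \partial_j\tilde\theta=\dv G_j+g_j,\qquad |G_j|+L|\nabla\tilde\theta|\le C\sigma_L,\qquad|g_j|\le C\sigma_L^2/L.
\end{equation}

\textit{Step 3: the estimate.} Replacing $F(\theta)v$ by $F(\tilde\theta)\tilde v$ changes the left-hand side by at most the last term on the right. By the divergence theorem on each triangle, it remains to bound the integral of $\varphi$ against the measure $\tilde v\cdot\nabla(F(\tilde\theta))$ on the interior of $U$. We split this integral with a $1$-Lipschitz cut-off $\zeta_1$ which is $0$ on $\{\tau\le3L\}$ and $1$ on $\{\tau\ge4L\}$.

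Let $z\in U$ with $\tau(z)\le4L$. Follow the segment to a nearest point of $\partial U$, and then turn around that point if it is an atom. This gives a chain of at most $C_L$ triangles, consecutive ones sharing a side, which ends at a boundary edge $\beta$. Hence $\sigma^*(z)\le\sigma_\beta$ and $|\tilde\theta(z)-\theta_\beta|\le C_L\sigma_\beta$. By \eqref{rough}, the part with $1-\zeta_1$ is bounded by the last two terms on the right.

On $\{\tau>3L\}$ we have $F'(\tilde\theta)\tilde v=f(\tilde\theta)+O(\|F\|_{C^1}\sigma_L)$, where $f(t)=F'(t)v$ or $f(t)=F'(t)\rho e^{it}$. By \eqref{compat} and an integration by parts, the part with $\zeta_1$ equals
\[
 -\sum_j\int f_j(\tilde\theta)\,G_j\cdot\nabla(\zeta_1\varphi)+O\Big(\frac{\|F\|_{C^2}}L\int|\varphi|\sigma_L^2\Big).
\]
The term with $\nabla\zeta_1$ lives on $\{\tau\le4L\}$ and is bounded as in the previous paragraph. The term with $\nabla\varphi$ is bounded by the last term on the right. Finally, $\int|\varphi|\sigma_L^2\le\int(|\varphi|+2L\Lip\varphi)\sigma^2$.
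\end{proof}

\subsection{Compactness and the energy of interfaces}

\begin{prop}\label{p:cpt}
Let $X_k$ be separated, $R_k\to\infty$, $\#X_k=O(R_k^2)$ and $D(X_k)=O(R_k)$. Along a subsequence, $\psi_{X_k}(R_k\,\cdot)$ converges in $L^1_{\rm loc}$ to a function $\mathbf 1_\Omega e^{6i\theta}\in BV(\R^2)$, and there are finite positive measures $\mu,\hat\mu$ with $|\mu-\hat\mu|\le C\alpha\hat\mu$ and
\[
 \frac1{R_k}\sum_x\varphi(x/R_k)h(x)\to\int\varphi\,d\mu,\qquad\frac1{R_k}\sum_x\varphi(x/R_k)d(x)\to\int\varphi\,d\hat\mu
\]
for all Lipschitz $\varphi$ with compact support. Moreover, in the sense of measures,
\begin{align}
 |\nabla(\mathbf 1_\Omega F(\theta))|&\le3.2\,\mu&&\text{for all $F:\T\to[-\tfrac12,\tfrac12]$ with }\Lip F\le10^4,\label{GB}\\
 \bar\gamma(e^{-i\theta}\nu)\,\cH^1|_{\partial^*\Omega}&\le\mu.\label{surf}
\end{align}
In \eqref{surf}, $\theta$ is the inner trace, $\nu$ is the outer normal, and $\bar\gamma\le\gamma$ is the support function of $\cW$.
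\end{prop}

\begin{proof}
The existence of $\hat\mu$ is weak-$*$ compactness. That of $\mu$, and its comparison with $\hat\mu$, follow from Proposition \ref{p:loc} and a diagonal argument.

\textit{Step 1: strong convergence.} Fix $F\in C^2(\T)$ and set $f_k=(\mathbf 1_UF(\theta))(R_k\,\cdot)$. In this step, constants may depend on $F$ and on the sequence. Proposition \ref{p:div} and Lemma \ref{l:edges} give
\[
 \Big|\int f_k\nabla\varphi\Big|\le C\|\varphi\|_\infty+CR_k^{-1/2}\Lip\varphi.
\]
Let $\e=R_k^{-2}<\delta<1$. The radial vector field $\Gamma$ with $\dv\Gamma=\eta_\e-\eta_\delta$ is supported in $B(0,\delta)$ and satisfies $\|\Gamma\|_{L^1}\le C\delta$ and $\|\nabla\Gamma\|_{L^1}\le C\log R_k$. Testing with the components of $\Gamma*u$, where $|u|\le1$, yields
\[
 \|f_k*\eta_\e-f_k*\eta_\delta\|_{L^1}\le C\delta+CR_k^{-1/2}\log R_k.
\]
The function $f_k$ is piecewise constant with total variation $O(R_k)$, so $\|f_k-f_k*\eta_\e\|_{L^1}\to0$. Thus $\limsup_k\|f_k-f_k*\eta_\delta\|_{L^1}\le C\delta$, and $(f_k)$ is precompact in $L^1_{\rm loc}$. Taking $F=\cos6\theta$ and $F=\sin6\theta$ gives the convergence of $\psi_{X_k}$. The limit has modulus $0$ or $1$.

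\textit{Step 2: proof of \eqref{GB}.} There is an absolute constant $K$ with the following property: any $F$ as in \eqref{GB} agrees at any two given points with some $F_1$ such that $|F_1|\le0.51$ and $\|F_1\|_{C^2}\le K$. (For nearby points, cut off the affine interpolant.) For such $F_1$ and every unit vector $v$, Proposition \ref{p:div} and Lemma \ref{l:edges} give in the limit
\[
 \Big|\int_\Omega F_1(\theta)\,v\cdot\nabla\varphi\Big|\le\Big(0.51\cdot6\,(1+\alpha)+\frac{CK}L+C_LK\alpha\Big)\int|\varphi|\,d\hat\mu.
\]
Choosing first $L$ and then $\alpha_0$, we obtain $|\nabla(\mathbf 1_\Omega F_1(\theta))|\le3.2\,\mu$.

If two functions have gradients bounded by the same measure, then so do their maximum and minimum, as one sees by mollifying. Hence the continuous $F$ which satisfy the inequality in \eqref{GB} form a closed sublattice of $C(\T)$. By the lattice version of the Stone--Weierstrass theorem, it contains every function which it interpolates at all pairs of points. This proves \eqref{GB}, and also that $\mathbf 1_\Omega e^{6i\theta}\in BV$.

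\textit{Step 3: proof of \eqref{surf}.} We use the blow-up method \cite{FM92}. At $\cH^1$-a.e.\ $z_0\in\partial^*\Omega$, the blow-ups of $\mathbf 1_\Omega e^{6i\theta}$ converge to $e^{6i\theta(z_0)}\mathbf 1_{\{z\cdot\nu<0\}}$. Those of $\mu$ and $\hat\mu$ converge to $g$ and $\hat g$ times the length measure on the tangent line, where $g$ and $\hat g$ are their densities with respect to $\cH^1|_{\partial^*\Omega}$. Let $r_k\to0$ slowly enough. Then the sets $e^{-i\theta(z_0)}(X_k-R_kz_0)$ with scales $r_kR_k$ are flat with normal $e^{-i\theta(z_0)}\nu$ and energy $g$. (By Proposition \ref{p:loc}, it suffices to arrange (F3) for countably many $\varphi$.) Therefore
\begin{equation}\label{blow}
 g\ge\gamma(e^{-i\theta(z_0)}\nu),
\end{equation}
and \eqref{surf} follows.
\end{proof}

Apply this to $X_k=\Lambda\cap R_kS$, where $S$ is a square with a side of normal $\nu$. On that side $\hat\mu$ has density $\gamma_\hex(\nu)$. So flat sequences exist, and by \eqref{blow},
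\begin{equation}\label{gup}
 \gamma\le(1+C\alpha)\gamma_\hex,\qquad\text{and}\quad\gamma\le\gamma_\hex\ \text{ if $V$ is short-range}.
\end{equation}

\subsection{Construction of polygonal crystals}

A flat sequence need not be in registry with $\Lambda$. We attach it to $\Lambda$ along a sparse row of dislocations, in the spirit of Read and Shockley \cite{RS}.

\begin{prop}\label{p:up}
Let $\Pi$ be a convex polygon with side lengths $l_i$ and outer normals $\nu_i$. Let $g_i$ be the energy of a flat sequence with normal $\nu_i$, and let $\e>0$. For large $R$ there are separated sets $Y_R$ with $\cE(Y_R)\le(\sum_il_ig_i+\e)R$ which agree with $\Lambda\cap R\Pi$ outside a neighborhood of $\partial(R\Pi)$ of width independent of $R$.
\end{prop}

\begin{proof}
Constants may depend on $V$, $\Pi$ and the flat sequences. We choose $\delta$ small, then $w$ large, then $k$ large, and finally let $R\to\infty$. The symbol $o(\cdot)$ refers to $k\to\infty$.

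\textit{Step 1: a surface cell.} Fix a side, write $X=X_k$ and $T=T_k$ for its flat sequence, and use its coordinates. In the band $|x_1|\le3T/4$, $-3\delta T\le x_2\le-2\delta T$ we have $\sum d=o(T)$ by (F2) and $\int|\psi_X-1|=o(T^2)$ by (F1). Hence the band contains a horizontal strip of height $3w$ on which $\sum d=o(1)$ and $\int|\psi_X-1|=o(T)$. This strip has no defects, and all its strains are $o(1)$. By Lemma \ref{l:edges} it lies in $U$, apart from a margin of width $3$.

Divide the part $|x_1|\le T/2$ of its middle third into blocks of height $w$ and length between $w^2$ and $2w^2$. In the $10$-neighborhood of each block, $X$ is within $o(1)$ of a rigid copy of $\Lambda$. For all but $o(T)$ blocks, which we call good, the rotation is $o(1)$. Near a good block, $X$ consists of points $x_\lambda=\lambda+t+o(1)$ with $\lambda\in\Lambda$, where $|t|\le1$ and $t$ depends on the block.

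Let $\kappa(x_2)$ increase linearly from $0$ to $1$ across the middle third of the blocks. We keep $X$ above the blocks and use $\Lambda$ below them. In a good block we use the points $\lambda+\kappa(\lambda_2)(x_\lambda-\lambda)$ which lie in it, and we leave the other blocks empty. Then we delete all atoms within distance $3$ of the vertical sides of the blocks. The result is separated. In good blocks the strains are $O(1/w)$, so $d\le Cw^{-2}$ away from the vertical sides. A good block thus costs $Cw$, and the whole seam adds at most $CT/w+o(T)$ to $D$.

The mirror image of the band, with $2\delta T\le x_2\le3\delta T$, contains $o(T^2)$ atoms by (F1) and (F2). Choose a height in it with only $o(T)$ atoms within distance $2$, and delete everything above. This adds $o(T)$ to $D$. The part of the result in the box $B=\{|x_1|\le T/2,\ |x_2|\le4\delta T\}$ is our cell. It agrees with $X$ for $|x_2|\le2\delta T$ and with $\Lambda$ near the bottom of $B$, and it is empty near the top.

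\textit{Step 2: assembly.} Along each side of $R\Pi$ we place translates of its cell by vectors of $\Lambda$. Their centers lie within distance $1$ of the side, with tangential spacing between $T+2$ and $T+6$. At each corner we leave out a length, independent of $R$, so large that each box is at distance at least $T$ from the other sides and from their boxes. Outside the boxes we use $\Lambda\cap R\Pi$. Finally we delete all atoms within distance $10$ of the lateral sides of the boxes. This defines a separated set $Y_R$.

Let $\varphi:Q\to[0,1]$ be $C/\delta$-Lipschitz, equal to $1$ on $\{|z_1|\le\frac12-2\delta,\ |z_2|\le\delta/2\}$, and supported in $\{|z_1|\le\frac12-\delta,\ |z_2|\le\delta\}$. Let $\Psi$ be the sum of the translates of $\varphi(\cdot/T)$ over all boxes. Within distance $\delta T/2$ of the support of such a translate, $Y_R$ is a translate of $X$. So on the support the two site energies $h$ differ by $O((\delta T)^{-3})$. By (F3), each box contributes at most $(g_i+C\delta)T+o(T)$ to $\sum\Psi h$.

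To $\sum(1-\Psi)h$ we apply Proposition \ref{p:loc}. Count with each box the atoms within distance $12$ of it. By (F2) and Step 1, a box contributes at most $C(\delta+1/w)T+o(T)$ to $\sum(1-\Psi)d$. It has $\sum d\le CT$, $\sum d^{1/2}\le CT^{3/2}$ and $\omega\le C/(\delta T)$, so its terms containing $\omega$ are $o(T)$. All other atoms have $d=0$, except for a number independent of $R$ near the corners. Summing over the boxes,
\[
 \limsup_{R\to\infty}\frac{\cE(Y_R)}R\le\sum_il_ig_i+C(\delta+1/w)+o(1).\qedhere
\]
\end{proof}

\subsection{Properties of $\gamma$}

\begin{prop}\label{p:hex}
We have $|\gamma-\gamma_\hex|\le C\alpha$. If $V$ is short-range, then $\gamma=\gamma_\hex$.
\end{prop}

\begin{proof}
By \eqref{gup}, only the lower bounds remain. By symmetry we may assume $\gamma_\hex(\nu)=\rho\,a_0\cdot\nu$. Take a flat sequence with normal $\nu$ and energy $g$. Its point reflection is flat with normal $-\nu$. Let $\Pi$ be the centered rectangle whose sides with normals $\pm\nu$ have length $1$, and whose other sides have a small length $t$. Proposition \ref{p:up} gives sets $Y_R$ with $\cE(Y_R)\le(2g+Ct)R$. We claim that
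\begin{equation}\label{claim}
 D(Y_R)\ge2\gamma_\hex(\nu)R-o(R).
\end{equation}
The proposition then follows as $t\to0$, from \eqref{coer} in general and from $\cE=D$ in the short-range case.

We use Euler's formula as in \cite{DF}. Let $k_f$ be the number of sides of a face $f$ of the bond graph, counted with multiplicity, and $k_\infty$ that of the unbounded face. Then $\sum_x(6-\deg x)/2\ge6+\sum_f(k_f-3)$. Call a bounded face which is not a triangle a \emph{hole}. Holes have $k_f\ge4$, so
\begin{equation}\label{Euler}
 D(Y_R)\ge k_\infty+\frac14\sum_{\rm holes}k_f+\frac12\sum_bs_b^2.
\end{equation}

Let $F(\theta)=(1-(20\theta)^4)_+^3$, so that $1-F\ge c|\theta|^4$ and $|F'|\le C|\theta|^3$. Let $K$ be the union of the closed bounded faces, and define
\[
 \xi=\xi_0\mathbf 1_K+F(\theta)(J-\xi_0)\mathbf 1_U,\qquad\xi_0=0.99\,a_0.
\]
Let $\varphi(x)$ be $4x\cdot\nu/(tR)$ truncated to $[-1,1]$. In the perfect crystal $\xi=\rho a_0$, and thus
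\begin{equation}\label{flux}
 \int\xi\cdot\nabla\varphi=2\gamma_\hex(\nu)R+o(R).
\end{equation}

To bound this integral from above, we apply the divergence theorem to the first term of $\xi$, and Proposition \ref{p:div} with $v=J$ and $v=a_0$ to the second. There are three kinds of boundary terms.
\begin{itemize}
\item An edge $\beta$ between a triangle and the unbounded face contributes at most $F+0.99(1+\alpha)(1-F)\le1-c|\theta_\beta|^4$.
\item An edge between a hole and the unbounded face contributes at most $1$.
\item An edge $\beta$ between a triangle and a hole contributes at most $\rho-0.99+\rho/20+C\alpha\le0.23\le\frac14-c|\theta_\beta|^4$.
\end{itemize}
Since $\int\sigma=O(R^{3/2})$, we obtain
\[
 \int\xi\cdot\nabla\varphi\le k_\infty+\frac14\sum_{\rm holes}k_f-c\sum_\beta|\theta_\beta|^4+\frac CL\sum_bs_b^2+C_L\sum_\beta\sigma_\beta(|\theta_\beta|+\sigma_\beta)^3+o(R).
\]
Fix $L$ with $C/L\le1/4$. By Young's inequality, the last sum with its prefactor is at most $c\sum|\theta_\beta|^4+C_L'\sum\sigma_\beta^4$. Since $\sum\sigma_\beta^4\le C_L\alpha^2\sum s_b^2$, for small $\alpha$ the right-hand side is at most that of \eqref{Euler} plus $o(R)$. With \eqref{flux} this proves \eqref{claim}.
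\end{proof}

\subsection{The Wulff inequality for polycrystals}

\begin{prop}\label{p:poly}
Let $(\Omega,\theta,\mu)$ be a limit as in Proposition \ref{p:cpt} with $|\Omega|>0$. Then $\mu(\R^2)\ge2\sqrt{|\cW||\Omega|}$. If equality holds, then $\theta$ is a constant $\theta_0$, the set $\Omega$ is a translate of a dilate of $e^{i\theta_0}\cW$, and $\mu$ is concentrated on $\partial\Omega$.
\end{prop}

\begin{proof}
We rescale so that $|\Omega|=1$, and divide $\bar\gamma$, $\cW$ and $\mu$ by $\min\bar\gamma=1+O(\alpha)$. We have $\rho<1.155$ and $(2\sqrt3/\pi)^{1/2}<1.0501$. So Proposition \ref{p:hex} gives, for small $\alpha$,
\[
 1\le\bar\gamma\le1.16,\qquad w:=2\sqrt{|\cW|}\le1.051\cdot2\sqrt\pi.
\]
Assume $\mu(\R^2)\le w$. It suffices to show that then equality and the other conclusions hold.

Let $\Omega^1$ be the set of density points of $\Omega$, and $M=\mu(\Omega^1)$. We write $P$ for the perimeter, and $p(A)=\cH^1(\partial^*A\cap\Omega^1)$ for $A\subset\Omega$. Let $F:\T\to[0,m]$ with $\Lip F\le10^4m$, and $A_t=\{z\in\Omega:F(\theta(z))>t\}$. The coarea formula and \eqref{GB}, applied to $F/m-\frac12$, give
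\begin{equation}\label{coarea}
 0.3\int_0^mp(A_t)\,dt\le mM.
\end{equation}
By the \emph{mass} of a subset of $\T$ we mean the area of its preimage under $\theta$.

\textit{Step 1: one orientation dominates.} Let $\ell=10^{-4}\pi/3$. Suppose that two subsets of $\T$ at distance at least $\ell$ both have mass at least $1/5$. Take $F$ with $m=1$ which is $0$ on one and $1$ on the other. Then $1/5\le|A_t|\le4/5$ for $0<t<1$. We use \eqref{surf}, \eqref{coarea}, the identity $2p(A)=P(A)+P(\Omega\setminus A)-P(\Omega)$ and the isoperimetric inequality to get
\begin{align*}
 \mu(\R^2)\ge P(\Omega)+M&\ge\int_0^1\Big(0.85P(\Omega)+0.15\big(P(A_t)+P(\Omega\setminus A_t)\big)\Big)dt\\
 &\ge2\sqrt\pi\Big(0.85+0.15\frac3{\sqrt5}\Big)>1.0512\cdot2\sqrt\pi.
\end{align*}
This exceeds $w$, so there are no such subsets.

Divide $\T$ into $10^4$ arcs of length $\ell$. If all had mass below $1/5$, some union of consecutive arcs would have mass in $[1/5,2/5)$. The complement of this union and of its two adjacent arcs would have mass above $1/5$, which is impossible. So one arc has mass at least $1/5$. Together with its two neighbors it forms a closed arc $I$ of length $3\ell$ and mass above $4/5$. Let $\theta_0$ be a median of the mass on $I$. It divides $I$ into closed arcs $I_\pm$, each of mass above $2/5$.

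\textit{Step 2: a trace inequality.} The idea of deriving it from the Wulff deficit comes from \cite{FMP}. Let $\gamma_0(\nu)=\bar\gamma(e^{-i\theta_0}\nu)$ and $\Delta=\int_{\partial^*\Omega}\gamma_0-w\ge0$. For $A\subset\Omega$ of finite perimeter, let $b(A)=\int_{\partial^*A\cap\partial^*\Omega}\gamma_0$. Applying \eqref{Wulff} to $A$ and to $\Omega\setminus A$ gives
\[
 w\sqrt{|A|}\le b+1.16\,p,\qquad w\sqrt{1-|A|}\le w+\Delta-b+1.16\,p.
\]
If $1-\sqrt{1-|A|}\le r\sqrt{|A|}$, it follows that $(1-r)b\le\Delta+1.16(1+r)p$. We may take $r=1/4$ if $|A|\le1/5$, and $r=1/2$ if $|A|\le3/5$. Integrating over the sets $A_t$ and using \eqref{coarea}, we find
\begin{equation}\label{trace}
 \int_{\partial^*\Omega}\gamma_0F(\theta)\le
 \begin{cases}
 m\,(\frac43\Delta+6.5M)&\text{if $\{F>0\}$ has mass at most }1/5,\\
 m\,(2\Delta+12M)&\text{if $\{F>0\}$ has mass at most }3/5.
 \end{cases}
\end{equation}

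\textit{Step 3: conclusion.} Set $F_0=\min\{0.14,\,2\dist(\cdot,I)\}$ and $F_\pm=\min\{3\ell,\,\dist(\cdot,I_\pm)\}$. Then $|\theta-\theta_0|\le\dist(\theta,I)+F_+(\theta)+F_-(\theta)$. The support function $\bar\gamma$ is $1.16$-Lipschitz, with values in $[1,1.16]$ on unit vectors. Therefore
\[
 \gamma_0(\nu)-\bar\gamma(e^{-i\theta}\nu)\le\gamma_0(\nu)\min\{0.14,\,2|\theta-\theta_0|\}\le\gamma_0(\nu)\,(F_0+2F_++2F_-)(\theta).
\]
By \eqref{trace}, the integral of the right-hand side over $\partial^*\Omega$ is at most
\[
 0.14\,(\tfrac43\Delta+6.5M)+12\ell\,(2\Delta+12M)\le0.2\,\Delta+0.93\,M.
\]
With \eqref{surf} this gives
\[
 w\ge\mu(\R^2)\ge\mu(\partial^*\Omega)+M\ge w+0.8\,\Delta+0.07\,M.
\]
Hence $\Delta=M=0$ and $\mu(\R^2)=\mu(\partial^*\Omega)=w$. By the equality case of \eqref{Wulff}, $\Omega$ is a translate of a dilate of $e^{i\theta_0}\cW$. By \eqref{GB} and $M=0$, the orientation is constant on this convex set. Its value lies in $I_+\cap I_-=\{\theta_0\}$.
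\end{proof}

\section{Physical interpretation of Theorem \ref{thm}}\label{s:phys}

The estimate \eqref{coer} allows a ground state to have of order $\sqrt N$ defects anywhere, which is enough for a network of grain boundaries. Our proof shows that, at this order, the defects and the elastic energy all sit at the surface.

\begin{prop}
Let $X_N$ be as in Theorem \ref{thm}{\rm(b)}, after the rigid motions, and let $X_N'$ be given by Lemma \ref{l:sep}. Then $\#(X_N\setminus X_N')=o(\sqrt N)$. For each $\e>0$, the sum of $d(x)$ over the atoms of $X'_N$ with $\dist(x/\sqrt N,\partial\Omega_V)\ge\e$ is $o(\sqrt N)$.
\end{prop}

\begin{proof}
By \eqref{chain}, both $\cE(X_N)$ and $\cE(X_N')$ equal $(c_V+o(1))\sqrt N$. Lemma \ref{l:sep} gives the first claim. Let $\varphi:\R^2\to[0,1]$ be Lipschitz, equal to $1$ on $\partial\Omega_V$ and to $0$ at distance at least $\e$ from it. By \eqref{chain} and Proposition \ref{p:poly}, every limit $\mu$ has mass $c_V$ and is concentrated on $\partial\Omega_V$. So $\sum(1-\varphi(x/\sqrt N))h(x)=o(\sqrt N)$, and Proposition \ref{p:loc} gives the second claim.
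\end{proof}

For a short-range well, Theorem \ref{thm}(c) says in addition that neither elastic relaxation nor misfit dislocations lower the surface tension below that of sticky discs.

\section{Future perspectives}\label{s:future}

We have derived the surface energy and the Wulff shape of a planar crystal from an elastic pair potential, with no reference lattice. For potentials with a tail, our proof locates $\cW$ within $O(\alpha)$ of the hexagon but does not determine its facets. We also bound the energy of grain boundaries only from below, so the full $\Gamma$-limit for polycrystals remains to be identified. Finally, we do not know whether the ground states of a smooth short-range well are exact subsets of $\Lambda$ for every $N$.

\appendix
\section{Appendix}

\begin{proof}[Proof of Proposition \ref{p:loc}]
As in \cite{Th06}, the point is that the terms of first order in the strain cancel because $\Lambda$ is stress-free.

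\textit{Step 1: dyadic decomposition.} Let $r$ run over $2,4,8,\dots$. Choose smooth $\kappa_r\ge0$, supported in $(\max\{4/3,r/4\},r)$, with $|\kappa_r^{(j)}|\le Cr^{-j}$ for $j\le2$, such that $\sum\kappa_r\le1$, with equality on $[3/2,\infty)$. Then $V_r=\kappa_rV$ satisfies $|V_r^{(j)}|\le C\alpha r^{-5-j}$. Set $S_r=\sum_\lambda V_r(|\lambda|)$, $P_r=\sum_\lambda|\lambda|V_r'(|\lambda|)$ and
\[
 h_r(x)=\sum_{y\in X}V_r(|x-y|)-S_r-\frac{P_r}6\sum_{b\ni x}s_b.
\]
By (V5), $6V(1)+\sum S_r=-6$ and $6V'(1)+\sum P_r=0$. Non-bonded pairs at distance below $3/2$ occur only at defects. Comparing with \eqref{d}, we get
\[
 2(h(x)-d(x))=\sum_rh_r(x)+O(\alpha d(x)).
\]
We will show that
\begin{equation}\label{scale}
 \Big|\sum_x\varphi h_r\Big|\le C\alpha r^{-1/2}\sum_x\big(\varphi+\min\{1,r\omega\}\big)d+C\alpha r^{-3/2}\sum_x\omega d^{1/2}.
\end{equation}
This suffices, since $\sum_rr^{-1/2}\min\{1,r\omega\}\le C\omega^{1/2}$. Below we use that $|\varphi(y)-\varphi(x)|\le C\min\{1,r\omega(x)\}$ whenever $|x-y|\le Cr$.

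Call $x$ \emph{good} if no defect lies within distance $100r$. Always $|h_r|\le C\alpha r^{-3}$, and each defect prevents at most $Cr^2$ atoms from being good. So the atoms which are not good satisfy the bound \eqref{scale}.

\textit{Step 2: expansion at a good atom.} If $x$ is good, then $B(x,90r)\subset U$ by Lemma \ref{l:edges}. Take $Z$ on this disc with $Z(x)=0$. Both $Z$ and its local inverses are $(1+C\alpha)$-Lipschitz. Lifting radial segments gives an inverse branch $u_x$ on $B(0,40r)$ with $u_x(0)=x$,  and $u_x\circ Z=\mathrm{id}$ on $B(x,20r)$ by connectedness.

Let $H$ be the centered lattice hexagon of side $4r$. The map $u_x$ is piecewise affine on $H$. It maps edges to bonds, and $\Lambda\cap H$ injectively onto a set of atoms containing $X\cap B(x,r)$. Let $\|s\|^2=\sum s_{u_x(b)}^2$, summed over the edges $b$ in $H$. By \eqref{FJM}, after a rotation,
\[
 u_x(\lambda)=x+\lambda+w(\lambda),\qquad w(0)=0,\qquad\|\nabla w\|_{L^2(H)}\le C\|s\|.
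\]
Summing along lattice paths gives $|w|\le Cr^{1/2}\|s\|$. Taylor expansion of $z\mapsto V_r(|z|)$ then yields
\[
 \sum_yV_r(|x-y|)=S_r+A(w)+O(\alpha r^{-4}\|s\|^2),\qquad A(v):=\sum_{\lambda\ne0}V_r'(|\lambda|)\frac\lambda{|\lambda|}\cdot(v(\lambda)-v(0)).
\]

For an edge $b=\{\lambda,\lambda'\}$ put $\epsilon_b(v)=(v(\lambda')-v(\lambda))\cdot(\lambda'-\lambda)$. The three values on a triangle determine the symmetric gradient of the affine interpolant of $v$. The functional $A$ vanishes on infinitesimal rigid motions. So Korn's inequality and the same path estimate give $|A(v)|\le C\alpha r^{-7/2}\|\epsilon(v)\|_{\ell^2}$ for all $v:\Lambda\cap H\to\R^2$. Consequently there are coefficients $c_b$, independent of $x$, with
\[
 A(v)=\sum_{b\subset H}c_b\,\epsilon_b(v),\qquad\|c\|_{\ell^2}\le C\alpha r^{-7/2},\qquad\|c\|_{\ell^1}\le C\alpha r^{-5/2}.
\]
By averaging we may take $c$ invariant under rotation by $\pi/3$. The choice $v(\lambda)=\lambda$ shows that $\sum c_b=P_r$. Since $|s_{u_x(b)}-\epsilon_b(w)|\le|w(\lambda')-w(\lambda)|^2$, we conclude that
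\[
 h_r(x)=\sum_{b\subset H}c_b\,s_{u_x(b)}-\frac{P_r}6\sum_{b\ni x}s_b+O(\alpha r^{-7/2}\|s\|^2).
\]
Each bond occurs in $\|s\|^2$ for at most $Cr^2$ atoms $x$. So the remainders satisfy the bound \eqref{scale}.

\textit{Step 3: cancellation.} In the sum over good $x$, the strain of a bond $b$ has the coefficient $\sum_x\varphi(x)k(x,b)$, where
\[
 k(x,b)=c_{u_x^{-1}(b)}-\frac{P_r}6\mathbf 1_{\{x\in b\}}
\]
and the first term is $0$ unless $b\subset u_x(H)$. The charts which occur differ from a single one by maps of the form \eqref{glue}. By the invariance of $c$, distinct atoms $x$ therefore evaluate $c$ on distinct translates of one edge. Hence $\sum_x|k(x,b)|\le C\alpha r^{-5/2}$.

There are at most $Cr^2$ bonds within distance $200r$ of each defect, and they satisfy the bound \eqref{scale}. For any other bond all translates occur, so $\sum_xk(x,b)=P_r/3-2P_r/6=0$. If $y$ is an endpoint of $b$, its contribution is thus at most
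\[
 C\alpha r^{-3/2}\omega(y)|s_b|\le C\alpha r^{-3/2}\omega(y)\,d(y)^{1/2}.
\]
This proves \eqref{scale}.
\end{proof}

\end{document}
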